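\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assu}[thm]{Assumption}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Berkovich fundamental groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

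\begin{abstract}
We prove that any non-elementary action on a tree of the fundamental group of the Berkovich space of a projective semistable variety comes from a locally finite tree, on which the action is locally pro-$p$ for the residue characteristic $p$. We deduce that for every prime $p$ there is a homotopy type of smooth projective Berkovich spaces which occurs only in residue characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field of residue characteristic $p\geq0$, let $C$ be a completed algebraic closure, and let $X$ be a smooth, projective, geometrically connected variety over $K$. The Berkovich space $|X_C|$ plays the role of the manifold of complex points of $X$. Its rational cohomology is well understood. Over a local field, Berkovich \cite{berk-tate} identified it with the weight-zero part of \'etale cohomology, and Vezzani \cite{vezz} showed that it is a realization of the motive of $X$ which computes its maximal Artin quotient. The functor of \cite{vezz} also exists with values in topological spaces, and much less is known about the homotopy types that it produces (see \cite{payne} for a survey). In this article we study the group
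$$\Gamma=\pi_1(|X_C|).$$

For the complex Betti realization, a basic result on fundamental groups is due to Gromov and Schoen \cite{gs}. Let us call an action on a simplicial tree \emph{non-elementary} if there are two hyperbolic elements whose axes have no common end. Their theorem says that a minimal non-elementary action of a K\"ahler group factors through a fibration over an orbifold curve. It contains the fact that K\"ahler groups are not free products \cite{gromov,abr}, and it is the starting point of the classification of local systems of rank two \cite{cs}.

The same statement for $\Gamma$ is false. The quotient of a product of two Drinfeld half planes by a torsion-free irreducible lattice in $\PGL_2(\Q_p)^2$ is a projective surface, and its group $\Gamma$ is the lattice. This group acts faithfully on a tree, whereas the fundamental group of a Berkovich curve is free. Complex geometry is of little help here. In mixed characteristic it only sees the profinite completion of $\Gamma$, and in characteristic $p$ it is not available.

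Our main result is the non-archimedean form of the theorem of Gromov and Schoen. It shows that the failure above is a pro-$p$ phenomenon. For $p=0$ we agree that a pro-$p$ group is trivial.

\begin{thm}\label{main}
Suppose that $X$ has a projective strictly semistable model over a finite extension of $K$, and let $\Gamma$ act non-elementarily on a simplicial tree $T_0$. Then $\Gamma$ acts cocompactly on a locally finite tree $T$ in such a way that:
\begin{enumerate}[(i)]
\item the stabilizers are finitely generated, and there is an equivariant map $T\to T_0$;
\item the closure of the image of $\Gamma$ in $\Aut(T)$ has an open pro-$p$ subgroup.
\end{enumerate}
\end{thm}

For example, if $\Gamma$ has infinitely many ends then it is virtually free (Corollary \ref{ends}). Similarly, a representation of $\Gamma$ in $\PGL_2(\Q_\ell)$, with $\ell\neq p$, which is non-elementary on the Bruhat--Tits tree factors through a virtually free group (Corollary \ref{ranktwo}). The next two results require no hypothesis on the reduction of $X$. In their proof, this hypothesis is replaced by the motivic nature of Berkovich cohomology.

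\begin{thm}\label{lattice}
Let $T_1$ and $T_2$ be locally finite trees whose vertices have valency at least $3$. Let $\Gamma_0\subset\Aut(T_1)\times\Aut(T_2)$ be a torsion-free cocompact lattice with $H^2(\Gamma_0,\Q)\neq0$. If $\Gamma_0\cong\pi_1(|X_C|)$, then the closure of the image of $\Gamma_0$ in each $\Aut(T_i)$ has an open pro-$p$ subgroup.
\end{thm}

In particular, the finitely presented simple groups of Burger and Mozes \cite{bm} do not occur in any characteristic. We also obtain that the topology of a Berkovich space can determine the residue characteristic of the base field.

\begin{cor}\label{char}
For every prime $q$ there is a smooth projective surface $S$ over $\Q_q$ with the following property. If $|X_C|$ is homotopy equivalent to $|S_{\mathbb{C}_q}|$, or merely has the same fundamental group, then $p=q$.
\end{cor}

We know of no earlier constraint on the homotopy types of smooth projective Berkovich spaces which separates two positive residue characteristics. The closest work known to us is that of Cartwright \cite{cart1,cart2}, who uses the Hodge index theorem on the components of the special fiber to restrict the topology of dual complexes of surfaces.

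The proof of Theorem \ref{main}(i) relies on the same input. We sum local inequalities over the vertices of the dual complex, as in the method of Garland \cite{garland} and in its non-linear versions \cite{in}. We then follow the strategy of Napier--Ramachandran \cite{nr} and Delzant--Gromov \cite{dg}, who build fibrations of K\"ahler manifolds out of proper pluriharmonic functions on coverings. Part (ii) is of a different nature, as intersection numbers do not see $p$. It rests on a comparison between the connected components of general and special fibers, which differ by the action of wild inertia. This is in the spirit of Raynaud's study of multiple fibers \cite{raynaud}.

In Section \ref{harm} we introduce harmonic functions on the dual complex. We construct the tree $T$ in Section \ref{tree} and we prove the pro-$p$ property in Section \ref{prop}. The applications are deduced in Section \ref{appl}.

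\section{Harmonic functions on the dual complex}\label{harm}

\begin{assu}\label{assu}
Until the end of Section \ref{prop} we suppose that, after a finite extension of $K$, the variety $X$ has a projective strictly semistable model.
\end{assu}

Let $Y$ be the geometric special fiber of such a model, over an algebraically closed field $k$, and let $\Delta$ be its dual complex. The space $|X_C|$ is homotopy equivalent to $\Delta$ by \cite[Section 5]{berk-contr}, so that $\Gamma=\pi_1(\Delta)$. For a component $E_v$ of $Y$, we let $\mcL_v$ and $s_v$ be the restrictions to $Y$ of the line bundle $\mcO(E_v)$ and of its canonical section. A uniformizer gives an isomorphism
\begin{equation}\label{dss}
\textstyle\bigotimes_v\mcL_v\cong\mcO_Y.
\end{equation}
We will only use these data on $Y$, together with an ample line bundle $L$.

If $\dim Y\leq1$ then Theorem \ref{main} holds with $T$ the universal cover of $\Delta$. If $\dim Y\geq3$ we replace $Y$ by a general hyperplane section. By Bertini's theorem, the only effect on the $2$-skeleton of $\Delta$ is to repeat some triangles, so $\Gamma$ does not change. \emph{We therefore assume that $Y$ is a surface.}

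Let $\tD$ be the universal cover of $\Delta$. It determines an \'etale covering $\tY\to Y$ with group $\Gamma$, whose strata are copies of the strata of $Y$. From now on, a vertex $v$, an edge $e$ and a triangle $\tau$ are simplices of $\tD$. They correspond to a smooth projective surface $E_v$, a smooth projective curve $C_e$ and a point of $\tY$. We keep the notation $\mcL_v$ and $s_v$ on $\tY$.

A \emph{function} is a real function on vertices, extended affinely to the simplices. If $\varphi$ takes integral values on vertices we put $\mcL^\varphi=\bigotimes\mcL_v^{\varphi(v)}$, which makes sense because $s_v$ trivializes $\mcL_v$ outside $E_v$. By \eqref{dss}, adding a constant to $\varphi$ does not change $\mcL^\varphi$. The restriction of $\mcL^\varphi$ to $E_v$ is represented by
$$D_v(\varphi)=\sum_{e=vv'}(\varphi(v')-\varphi(v))\,C_e,$$
and we use the same formula for real functions. For an edge $e=vv'$ we put
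\begin{equation}\label{deg}
\deg_e\varphi=D_v(\varphi)\cdot C_e=(\varphi(v')-\varphi(v))(C_e^2)_{E_v}+\sum_{\tau\supset e}(\varphi(x_\tau)-\varphi(v)),
\end{equation}
where $x_\tau$ is the third vertex of $\tau$. For integral $\varphi$ this is the degree of $\mcL^\varphi$ on $C_e$. It is therefore symmetric in $v$ and $v'$, which amounts to the triple point formula
\begin{equation}\label{triple}
(C_e^2)_{E_v}+(C_e^2)_{E_{v'}}=-\#\{\tau\supset e\}.
\end{equation}

\begin{dfn}
A function $\varphi$ is \emph{balanced} along $e$ if $\deg_e\varphi=0$. It is \emph{harmonic} if $D_v(\varphi)\cdot L=0$ for all $v$, and \emph{pluriharmonic} if $D_v(\varphi)$ is numerically trivial for all $v$.
\end{dfn}

Harmonic functions are those of the $1$-skeleton with the positive weights $L\cdot C_e$, so they satisfy the maximum principle. A pluriharmonic function is balanced along all edges.

\begin{prop}\label{bochner}
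Let $H$ be a subgroup of $\Gamma$. Let $h$ be an $H$-invariant harmonic function whose increments are square summable over the edges of $\tD/H$. Then $h$ is pluriharmonic.
\end{prop}

\begin{proof}
The sum $\sum_vD_v(h)^2=\sum_v\sum_{e=vv'}(h(v')-h(v))\deg_eh$, taken over the vertices of $\tD/H$, converges absolutely. It vanishes because each edge occurs twice, with opposite signs. By the Hodge index theorem $D_v(h)^2\leq0$, with equality only if $D_v(h)$ is numerically trivial.
\end{proof}

\begin{dfn}
A \emph{wall} is a non-empty connected subset $\Lambda\subset\tD$ containing no vertex, together with a function $\varphi$ on the simplices meeting $\Lambda$, such that:
\begin{enumerate}[(i)]
\item for every closed simplex $\sigma$ meeting $\Lambda$, the set $\Lambda\cap\sigma$ is the zero set of $\varphi$ in $\sigma$;
\item $\varphi$ is balanced along all edges meeting $\Lambda$.
\end{enumerate}
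\end{dfn}

A wall is a graph, whose \emph{nodes} are its points on edges. It is a two-sided track in the sense of Dunwoody \cite{dunwoody}. As $\tD$ is simply connected, a wall cuts it into two connected \emph{sides}. We call them positive and negative according to the sign of $\varphi$.

\begin{prop}\label{max}
Let $(\Lambda,\varphi)$ be a wall, and let $\psi$ be balanced along the edges meeting $\Lambda$. If $\psi|_\Lambda$ attains its maximum or its minimum, then there are $a,b\in\R$ such that $\psi=a\varphi+b$ on all simplices meeting $\Lambda$.
\end{prop}

\begin{proof}
Let $n$ be a node on an edge $e$. On the triangles containing $e$ write $\psi=a\varphi+b+\psi'$, with $\psi'=0$ on $e$. Then $\sum_{\tau\supset e}\psi'(x_\tau)=0$ by \eqref{deg}. Let $n_\tau$ be the other node in $\tau$, and let $\lambda_\tau>0$ be its barycentric coordinate at $x_\tau$. We have $\psi(n_\tau)-\psi(n)=\lambda_\tau\psi'(x_\tau)$, and hence
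$$\sum_{\tau\supset e}\lambda_\tau^{-1}\big(\psi(n_\tau)-\psi(n)\big)=0.$$
If $\psi|_\Lambda$ is extremal at $n$, it is then extremal at each $n_\tau$, and $\psi=a\varphi+b$ on each $\tau\supset e$. We conclude by the connectedness of $\Lambda$.
\end{proof}

\section{The tree of leaves}\label{tree}

We fix a non-elementary action of $\Gamma$ on a tree $T_0$. After a subdivision, we may assume that it has no inversions. The aim of this section is to prove Theorem \ref{main}(i). We first use the action to produce a wall.

\begin{prop}\label{wall}
There is a wall $(\Lambda,\varphi)$ with the following properties.
\begin{enumerate}[(i)]
\item Two translates of $\Lambda$ are disjoint or equal, and each simplex meets finitely many of them.
\item The stabilizer $H$ of $\Lambda$ preserves $\varphi$, acts cocompactly on $\Lambda$ and fixes a point of $T_0$.
\item Each side of $\Lambda$ contains points separated from $\Lambda$ by arbitrarily many translates of $\Lambda$.
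\end{enumerate}
\end{prop}

\begin{proof}
For an equivariant map $f$ from the vertices of $\tD$ to the metric tree $T_0$ and an edge $e=vv'$, we put $r_e=d(f(v),f(v'))$. These maps form a finite product of copies of $T_0$, which is a complete CAT(0) space. The energy $\sum_{e\subset\Delta}(L\cdot C_e)r_e^2$ is continuous and convex on it. Its sublevel sets are bounded, since the points moved a bounded amount by two hyperbolic elements with no common end form a bounded set. We can therefore choose $f$ of minimal energy.

Fix a vertex $v$. For each direction $i$ of $T_0$ at $f(v)$, consider the effective $\R$-divisor $A_i=\sum r_eC_e$ on $E_v$. Here the sum runs over the edges $e=vv'$ such that $f(v')$ lies in the direction $i$. Moving $f(v)$ in this direction does not decrease the energy, so that $A_i\cdot L\leq\sum_{j\neq i}A_j\cdot L$. The numbers $A_i\cdot L$ are then the lengths of the sides of a closed plane polygon. In other words, there are unit vectors $\nu_i\in\R^2$ with $\sum(A_i\cdot L)\nu_i=0$. As $A_i\cdot A_j\geq0$ for $i\neq j$, the Hodge index theorem gives
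\begin{equation}\label{local}
Q_v:=\sum_iA_i^2-\sum_{i\neq j}A_i\cdot A_j\ \leq\ \sum_{i,j}\langle\nu_i,\nu_j\rangle A_i\cdot A_j\ \leq\ 0.
\end{equation}

By \eqref{triple}, the sum of the $Q_v$ over the vertices of $\Delta$ equals
$$\sum_{\tau\subset\Delta}\Big(\sum_{\text{corners of }\tau}\pm2r_er_{e'}-\sum_{e\subset\tau}r_e^2\Big).$$
Here $e$ and $e'$ are the edges at the corner, and the sign is $+$ if and only if their images leave in the same direction. If $e''$ is the third edge, we have $\pm2r_er_{e'}\geq r_e^2+r_{e'}^2-r_{e''}^2$. The inequality is strict if the images of the three vertices do not lie on a geodesic. Hence each triangle gives a non-negative contribution. We deduce that equality holds everywhere in \eqref{local}, and that the vertices of each triangle are mapped into a geodesic. In particular, $f$ extends to an equivariant map $\tD\to T_0$ which sends each simplex affinely onto a segment.

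Equality in \eqref{local} says that $\sum A_j\otimes\nu_j$ is numerically trivial, and that $\nu_j=-\nu_i$ whenever $i\neq j$ and $A_i\cdot A_j>0$. Intersecting with a component $C_e$ of $A_i$ and pairing with $\nu_i$, we get
\begin{equation}\label{bal}
\Big(A_i-\sum_{j\neq i}A_j\Big)\cdot C_e=0.
\end{equation}

We now choose equivariantly a point inside each edge of $T_0$, avoiding the images of the vertices of $\tD$. Let $c$ be one of these points, and let $\varphi$ be the composition of $f$ with the signed distance from $c$. If an edge $e$ meets $f^{-1}(c)$, then $\deg_e\varphi$ is, up to sign, the left hand side of \eqref{bal}. So the components of $f^{-1}(c)$ are walls.

As $c$ varies, these walls form an invariant, locally finite, disjoint family. This implies (i) and (ii) for each of them. The tree dual to the family maps equivariantly to $T_0$, so some element of $\Gamma$ is hyperbolic on it. Any wall on the axis of this element satisfies (iii).
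\end{proof}

We fix such a wall. The group $H$ is finitely generated, as it acts freely and cocompactly on the connected graph $\Lambda$. By (iii), each side contains infinitely many $H$-orbits of vertices.

\begin{prop}\label{h}
There is an $H$-invariant pluriharmonic function $h\colon\tD\to(0,1)$ such that the map $\tD/H\to(0,1)$ is proper and $\Lambda$ is a level set of $h$. On $\tD/H$, it tends to $0$ at infinity on the negative side and to $1$ on the positive side.
\end{prop}

\begin{proof}
The group $\Gamma$ contains a free group of rank two which acts freely on $T_0$, and hence on $\Gamma/H$. So $\ell^2(\Gamma/H)$ has no almost invariant vectors, and the Laplacian of the weighted $1$-skeleton of $\tD/H$ is invertible on $\ell^2$.

Let $\chi$ be equal to $1$ on the vertices of the positive side and to $0$ on the others. Its increments are finitely supported on $\tD/H$. Hence there is a harmonic function $h$ with $h-\chi\in\ell^2$, and it is pluriharmonic by Proposition \ref{bochner}. It has the stated limits, so that $0<h<1$ by the maximum principle. Properness follows.

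By Proposition \ref{max} we have $h=a\varphi+b$ on the simplices meeting $\Lambda$. The vertices of the negative side span a connected graph, on which $h$ is not constant and attains its maximum $m$. Choose a vertex $v$ of this graph with $h(v)=m$ which has a neighbor of smaller value. By harmonicity, $v$ also has a neighbor of larger value, which must lie on the positive side. Therefore $a>0$ and $m<b$. In the same way $h>b$ on the positive side, so that $\Lambda=h^{-1}(b)$.
\end{proof}

\begin{prop}\label{comm}
All the conjugates of $H$ are commensurable.
\end{prop}

\begin{proof}
Let $\Lambda'\neq\Lambda$ be a translate of $\Lambda$, with stabilizer $H'$. It lies on one side of $\Lambda$, say the negative one. The images of its nodes in $\tD/H$ form a locally finite set, on which $h$ is positive and tends to $0$. So $h|_{\Lambda'}$ attains its maximum, and it is constant by Proposition \ref{max}. By properness, the nodes of $\Lambda'$ lie in finitely many $H$-orbits.

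An element sending a node of $\Lambda'$ to another one belongs to $H'$. Hence $H\cap H'$ has finitely many orbits on these nodes. Since $H'$ acts freely on them, $H\cap H'$ has finite index in $H'$. The statement follows by conjugation.
\end{proof}

We now consider all the translates $h_\gamma=h\circ\gamma^{-1}$ and the map $\bh=(h_\gamma)_\gamma\colon\tD\to\R^{\Gamma/H}$.

\begin{dfn}
A \emph{leaf} is a connected component of a fiber of $\bh$. It is \emph{singular} if it contains a vertex, and \emph{regular} otherwise. A \emph{strip} is a connected component of the complement of the singular leaves.
\end{dfn}

Let $\Lambda'$ be a component of a level set of some $h_\gamma$ which contains no vertex. It is a wall. By Propositions \ref{h} and \ref{comm}, any other translate $h_{\gamma'}$ is invariant under a group acting cocompactly on $\Lambda'$. Proposition \ref{max} then shows that $h_{\gamma'}$ is an affine function of $h_\gamma$ on the simplices meeting $\Lambda'$. It follows that the image of any simplex by $\bh$ is a point or a segment, and that the regular leaves are precisely the walls $\Lambda'$ of this kind.

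If $h_\gamma$ is not constant on an edge $e$, the compact interval $h_\gamma(e)$ contains finitely many values of $h_\gamma$ at vertices. So each edge meets finitely many singular leaves. These leaves cut each triangle into finitely many open bands, which are glued along entire open intervals of the edges. Thus a strip is the product of a regular leaf and an open interval, and each of its two ends lies in a singular leaf.

The space of leaves $T'$ is therefore a graph, with the singular leaves as vertices and the strips as edges. It is a tree because every wall separates, and $\Gamma$ acts cocompactly on it.

\begin{dfn}
We let $\eps_0$ be the strip containing $\Lambda$, and we let $T\subset T'$ be the convex hull of the translates of $\eps_0$.
\end{dfn}

\begin{rmk}\label{unb}
A strip contains at most two translates of $\Lambda$, since its stabilizer acts affinely on the interval parametrizing its leaves. By Proposition \ref{wall}(iii), both sides of $\eps_0$ in $T$ are unbounded. The same is then true for every edge of $T$.
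\end{rmk}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Each vertex or edge of $T$ lies on a segment joining two translates of $\eps_0$. By Proposition \ref{comm}, it is fixed by a subgroup of finite index of $H$.

Let $w$ be a vertex of $T$, fixed by such a subgroup $H_1$. The corresponding leaf lies in a level set of $h$, so it meets finitely many $H_1$-orbits of simplices. As $\Gamma$ acts freely on simplices, $H_1$ has finite index in the stabilizer $\Gamma_w$. Moreover, the edges of $T$ at $w$ form finitely many $H_1$-orbits, each of which is finite. Hence $T$ is locally finite, and its stabilizers are commensurable with $H$. In particular they are finitely generated and they fix a point of $T_0$. Choosing such points equivariantly, we obtain a map $T\to T_0$.
\end{proof}

\section{The pro-\texorpdfstring{$p$}{p} property}\label{prop}

The data attached to $Y$ in Section \ref{harm} are defined over a finitely generated subring of $k$. By specialization, we obtain data of the same kind over the algebraic closure of a finite field, with the same dual complex and the same numbers $(C_e^2)_{E_v}$ and $L\cdot C_e$. The wall $\Lambda$, the function $h$ and the tree $T$ only depend on these numbers, and $h$ remains pluriharmonic by Proposition \ref{bochner}.

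If $k$ has characteristic $0$, we can specialize to two different characteristics, and a profinite group which is virtually pro-$p$ for two different primes is finite. We may then make the following assumption.

\begin{assu}
In this section $p>0$ and $k=\Fbar_p$.
\end{assu}

We call a strip \emph{active} if $h$ is not constant on it. An active strip has a lower end and an upper end.

\begin{dfn}
Let $\eps$ be an active strip, and let $Y_\eps\subset\tY$ be the union of the curves $C_e$ for $e$ meeting $\eps$. We let $U_\eps$ be the group of pairs $(\psi,y)$ where:
\begin{enumerate}[(i)]
\item $\psi$ is a function of the form $ah+b$ on the simplices meeting $\eps$, with integral values at their vertices;
\item $y$ is a trivialization of $\mcL^{-\psi}$ on $Y_\eps$.
\end{enumerate}
We identify $\psi$ with $\psi+1$ by means of \eqref{dss}. We let $N_\eps$ be the subgroup of the elements of $H$ which stabilize $\eps$ and act trivially on $U_\eps$.
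\end{dfn}

Since $Y_\eps$ is connected, the pairs with $a=0$ form the group $k^\times$, and $U_\eps/k^\times$ is cyclic. One may think of $U_\eps$ as the group of monomials on an annulus with skeleton $\eps$. The following result allows us to cross a singular level of $h$.

\begin{prop}\label{cross}
Let $\eps$ be an active strip, and let $Z$ be the connected component of a level set of $h$ containing its upper end. Then $N_\eps$ has finite index in the stabilizer of $\eps$ in $H$. Moreover, there is an active strip $\eps'$ with lower end in $Z$ such that $N_\eps$ and $N_{\eps'}$ have a common subgroup which is normal and of $p$-power index in both.
\end{prop}

\begin{proof}
Let $J$ be the stabilizer of $Z$ in $H$. It contains the stabilizer in $H$ of any active strip with an end in $Z$. It has finitely many orbits on the simplices meeting $Z$. We proceed in several steps.

\medskip
\emph{Step 1: a monomial along $Z$.} Consider the $J$-invariant functions $\psi$ on the simplices meeting $Z$ such that:
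\begin{itemize}
\item $D_v(\psi)$ is numerically trivial for $v\in Z$;
\item $\psi$ is balanced along the edges meeting $Z$;
\item $\psi$ and $h-h(Z)$ have the same sign ($-$, $0$ or $+$) at each vertex.
\end{itemize}
These are finitely many rational linear equalities and inequalities, and $h-h(Z)$ satisfies them. We can then choose such a $\psi$ with integral values. By Proposition \ref{max}, it is an increasing affine function of $h$ on the simplices meeting any given active strip with an end in $Z$.

Let $W\subset\tY$ be the union of the strata of the simplices meeting $Z$. The quotient $W/J$ is a projective scheme over $\Fbar_p$, on which $\mcL^{-\psi}$ descends to a numerically trivial line bundle. Such a line bundle is torsion (see \cite[Lemma 2.16]{keel}). Replacing $\psi$ by a multiple, we obtain a $J$-invariant trivialization $u$ of $\mcL^{-\psi}$ on $W$.

The pair $(\psi,u)$, which we also denote by $u$, is a non-constant element of $U_\eps$. So $U_\eps=k^\times\times y^\Z$ with $y^m=u$ for some $m\geq1$. The stabilizer of $\eps$ in $H$ multiplies $y$ by $m$-th roots of unity, which proves the first claim.

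\medskip
\emph{Step 2: the components of the nearby fibers.} Let $\Omega$ be an algebraic closure of $k(z)$ and let $G=\Aut(\Omega/k(z))$. Suppose that $U$ is an abelian extension of $\Z$ by $k^\times$ with a non-constant element $u$. We let $\Pi(U)$ be the set of homomorphisms $U\to\Omega^\times$ which are the identity on $k^\times$ and send $u$ to $z$. Such homomorphisms are injective. As a $G$-set, $\Pi(U)$ is isomorphic to the set $R_n$ of $n$-th roots of $z$, for some $n$ prime to $p$.

Let $\sigma$ be an edge or a triangle meeting $Z$ on which $\psi$ is not constant. We let $U_\sigma$ be the group of pairs $(a\psi,y)$, where $a\in\Q$ is such that $a\psi$ has integral increments on all simplices containing $\sigma$, and $y$ trivializes $\mcL^{-a\psi}$ on the stratum of $\sigma$. We put $\Pi_\sigma=\Pi(U_\sigma)$. For $e\subset\tau$, restriction gives maps $U_e\to U_\tau$ and $\Pi_\tau\to\Pi_e$. For any connected diagram of such maps, we claim that
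\begin{equation}\label{kummer}
\colim\Pi_\sigma=\Pi(\lim U_\sigma).
\end{equation}
Indeed, the left hand side is a quotient of any $\Pi_\sigma$, so it is isomorphic to some $R_n$. An equivariant map $\Pi_\sigma\to R_n$ is the evaluation at a unique $y_\sigma\in U_\sigma$ with $y_\sigma^n=u$. By uniqueness, the $y_\sigma$ define an element of $\lim U_\sigma$. So the natural map in \eqref{kummer} is injective, and it is surjective because $G$ acts transitively on its target.

Let $\Pi^+$ be the colimit of the $\Pi_\sigma$ over the simplices meeting $Z$ which have a positive vertex. The connected components of this diagram correspond to the active strips $\eps'$ with lower end in $Z$. The limit of the $U_\sigma$ over such a component is $U_{\eps'}$. Hence
$$\Pi^+=\coprod_{\eps'}\Pi(U_{\eps'}).$$
The group $J$ acts on $\Pi^+$, and the stabilizer of a point of $\Pi(U_{\eps'})$ is $N_{\eps'}$. We define $\Pi^-$ in the same way, using negative vertices. It contains $\Pi(U_\eps)$.

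\medskip
\emph{Step 3: the components of the general fiber.} Let $\sigma$ be a vertex or an edge contained in $Z$. Then $u_\sigma=u\prod_xs_x^{\psi(x)}$ is a rational function on the stratum of $\sigma$. If it is not constant, we let $F_\sigma$ be the algebraic closure of $k(u_\sigma)$ in the function field of the stratum. We let $\Pi_\sigma$ be the finite set of $k$-embeddings $F_\sigma\to\Omega$ sending $u_\sigma$ to $z$.

We consider the diagram formed by these sets, and by the sets $\Pi_\sigma$ of Step 2 for the simplices on which $\psi$ takes both positive and negative values. Its arrows are the following.
\begin{enumerate}[(a)]
\item The maps $\Pi_\tau\to\Pi_e$ of Step 2.
\item For an edge $e\subset Z$ with $u_e$ non-constant and $v\in e$, the map $\Pi_e\to\Pi_v$ induced by the restriction $F_v\to F_e$.
\item For a triangle $\tau$ with signs $(-,0,+)$ and middle vertex $v$, a map $\Pi_\tau\to\Pi_v$.
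\end{enumerate}
To define (c), note that at the point $\tau$ of $E_v$ the function $u_v$ is a unit times $t_1^{a_1}t_2^{-a_2}$, with $a_1,a_2>0$ and $t_1,t_2$ local coordinates. A toric resolution of this point of indeterminacy has a unique exceptional curve on which $u_v$ is not constant. The function field of this curve is generated by a primitive monomial, that is, by a generator of $U_\tau/k^\times$. We restrict $F_v$ to this field.

Let $\Pi^0$ be the colimit of the diagram. It carries commuting actions of $G$ and $J$, and the orbits of $G$ are finite. Fix places of $\Omega$ above $z=0$ and $z=\infty$, and let $P^+$ and $P^-$ be their wild inertia groups. We claim that there are $J$-equivariant bijections
\begin{equation}\label{wild}
\Pi^0/P^+\cong\Pi^+,\qquad\Pi^0/P^-\cong\Pi^-.
\end{equation}
By symmetry, we only treat the first one.

Let $v\in Z$ be such that $u_v$ is not constant. Let $\widehat E\to E_v$ be a toric resolution of $u_v$ as above, and let $\widehat E\to B\to\mathbb{P}^1$ be the Stein factorization, so that $F_v=k(B)$. The points $b\in B$ above $0$ correspond to the connected components $D$ of the divisor of zeros of $u_v$ on $E_v$. We let $U_D$ be the limit of the $U_\sigma$ over the curves of $D$ and their intersection points.

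An element of $\Pi_v$ determines such a point $b$, and it extends uniquely, compatibly with the chosen place, to the henselization $F_b$ of $F_v$ at $b$. Two elements are conjugate under $P^+$ if and only if they give the same $b$ and agree on the maximal tamely ramified subextension of $F_b$. This subextension is generated by the roots of $u_v$ in $F_b$ of order prime to $p$.

Let $n$ be prime to $p$. By Hensel's lemma and the theorem on formal functions, the $n$-th roots of $u_v$ in $F_b$ are its $n$-th roots on the formal completion of $\widehat E$ along the fiber over $b$. They can only exist if $n$ divides the order of $u_v$ along every curve of $E_v$ meeting $D$. For a polar curve, this is seen at the point where the fiber meets the exceptional curve of (c). When this divisibility holds, we divide a root by $\prod_xs_x^{\psi(x)/n}$ and restrict it to the reduced fiber. This gives a bijection onto the $n$-th roots of $u$ in $U_D$. Indeed, sections of a $\mu_n$-torsor are insensitive to nilpotent thickenings, and the fiber maps onto $D$ with connected fibers. We have proved that
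$$\Pi_v/P^+=\coprod_D\Pi(U_D).$$
By \eqref{kummer}, this is the colimit of the $\Pi_\sigma$ over the simplices containing $v$ with signs $(0,+)$ or $(0,+,+)$.

The same argument on the curve $C_e$, for $e\subset Z$, gives $\Pi_e/P^+=\coprod_\tau\Pi_\tau$, where $\tau\supset e$ runs over the triangles with signs $(0,0,+)$. The group $P^+$ acts trivially on the remaining sets of the diagram.

All these identifications are given by restricting roots of $u$. Under them, the arrows (b) and (c) become the maps $\Pi_\tau\to\Pi_e$ from the triangles with signs $(0,0,+)$ and $(-,0,+)$ to their edges with signs $(0,+)$. We have thus recovered all the objects and arrows of the diagram defining $\Pi^+$. As colimits commute with each other, this proves \eqref{wild}.

\medskip
\emph{Step 4: conclusion.} Choose $x\in\Pi^0$ whose image in $\Pi^-$ lies in $\Pi(U_\eps)$. Its image in $\Pi^+$ lies in some $\Pi(U_{\eps'})$. By \eqref{wild}, the group $N_\eps$ is the stabilizer in $J$ of the finite orbit $P^-x$. Its action on this orbit commutes with the transitive action of $P^-$. It therefore acts through a group acting freely on $P^-x$, and the cardinality of $P^-x$ is a power of $p$. Hence the stabilizer $J_x$ is normal and of $p$-power index in $N_\eps$. The same holds for $J_x$ in $N_{\eps'}$.
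\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
For a subgroup $N$ of $H$, let $\overline N$ be the closure of its image in $\Aut(T)$. It is a profinite group. We let $O^p(\overline N)$ be its smallest closed normal subgroup with pro-$p$ quotient. This subgroup does not change if $N$ is replaced by a normal subgroup of $p$-power index.

Let $\eps\neq\eps_0$ be an active strip on the negative side of $\Lambda$. Applying Proposition \ref{cross} repeatedly, we get a sequence of active strips whose images under $h$ are consecutive intervals. By properness, after finitely many steps the interval contains $h(\Lambda)$. As $\Lambda$ is a whole level set, the last strip is $\eps_0$. On the positive side we argue in the same way with $1-h$. Thus
$$O^p(\over{}\!\!\overline{N_{\eps_0}})=O^p(\overline{N_\eps})$$
for every active strip $\eps$. The group $N_\eps$ fixes the segment of $T'$ joining $\eps_0$ and $\eps$.

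Let $e$ be any edge of $T$. By Remark \ref{unb}, the side of $e$ opposite to $\eps_0$ is unbounded. Since $H$ preserves the distance to $\eps_0$ and $h$ is proper on $\tD/H$, this side contains an active strip. Hence $O^p(\overline{N_{\eps_0}})$ fixes $e$. We conclude that this group is trivial, that is, $\overline{N_{\eps_0}}$ is a pro-$p$ group. Finally, $N_{\eps_0}$ has finite index in $H$ by Proposition \ref{cross}, so $\overline{N_{\eps_0}}$ is open in the closure of the image of $\Gamma$.
\end{proof}

\begin{rmk}
The proof shows that $\overline H$ is an extension of a finite cyclic group by a pro-$p$ group. For the quotients of a product of two Drinfeld half planes, one recognizes the structure of an Iwahori subgroup of $\PGL_2(\Q_p)$.
\end{rmk}

\section{The residue characteristic of a homotopy type}\label{appl}

We start with two consequences of Theorem \ref{main} for semistable varieties.

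\begin{cor}\label{ends}
Let $X$ be as in Assumption \ref{assu}. Suppose that $\Gamma$ acts non-elementarily on a tree in which all sufficiently long segments have finite pointwise stabilizers. Then $\Gamma$ is virtually free. This holds in particular if $\Gamma$ has infinitely many ends.
\end{cor}

\begin{proof}
Let $T$ be given by Theorem \ref{main}. A vertex stabilizer $\Gamma_w$ fixes a point $x$ of the given tree. For any $\gamma$, its subgroup $\Gamma_w\cap\gamma\Gamma_w\gamma^{-1}$ has finite index and fixes the segment from $x$ to $\gamma x$, which can be arbitrarily long. So $\Gamma$ acts cocompactly on $T$ with finite stabilizers, and it is virtually free (see \cite{serre}). The last claim follows from Stallings' theorem on ends.
\end{proof}

\begin{rmk}\label{vfree}
Let $\rho$ be a homomorphism defined on $\Gamma$ which has finite image on each vertex stabilizer $\Gamma_w$ of $T$. Then $\rho$ factors through a virtually free group. Indeed, let $M$ be the normal subgroup generated by the groups $\Gamma_w\cap\ker\rho$. After subdividing $T$, the quotient $T/M$ is a tree, and $\Gamma/M$ acts on it cocompactly with finite stabilizers.
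\end{rmk}

\begin{cor}\label{ranktwo}
Let $X$ be as in Assumption \ref{assu}, and let $F$ be a non-archimedean local field of residue characteristic $\ell\neq p$. If a homomorphism $\rho\colon\Gamma\to\PGL_2(F)$ acts non-elementarily on the Bruhat--Tits tree, then it factors through a virtually free group.
\end{cor}

\begin{proof}
By Theorem \ref{main}, each $\Gamma_w$ has a subgroup $N$ of finite index which acts through a pro-$p$ group on $T$, and hence on the image of $T$ in the Bruhat--Tits tree. This image has at least three ends, so the closure of $\rho(N)$ acts faithfully on it and is a pro-$p$ group. Being a compact subgroup of $\PGL_2(F)$, it is also virtually pro-$\ell$. It is therefore finite, and we conclude by Remark \ref{vfree}.
\end{proof}

We now drop Assumption \ref{assu}.

\begin{proof}[Proof of Theorem \ref{lattice}]
By \cite[Theorem 6.5]{dj}, after a finite extension of $K$ there is an alteration $X'\to X$ such that $X'$ is geometrically connected and satisfies Assumption \ref{assu}. We obtain a homomorphism $\rho\colon\Gamma'=\pi_1(|X'_C|)\to\Gamma_0$, with image $\Gamma_1$.

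The subgroup $\Gamma_1$ has finite index. Indeed, it defines a connected topological covering of $X_C$, which is a smooth analytic space. The proper space $X'_C$ maps to it, and its image is a closed analytic subset of full dimension. The covering is then equal to this image, so it is compact.

Moreover, $\rho$ does not factor through a virtually free group. To see this, recall that the rational motive of $X_C$ is a direct summand of that of $X'_C$. The Berkovich realization \cite[Theorem 1.1 and Section 2]{vezz} then shows that the second map in
$$H^2(\Gamma_0,\Q)\to H^2(|X_C|,\Q)\to H^2(|X'_C|,\Q)$$
is injective. The first map is injective as well, as for the fundamental group of any complex. So the composite is non-zero, while a virtually free group has no rational cohomology in degree $2$.

The cocompact lattice $\Gamma_1$ acts minimally and non-elementarily on $T_1$. We apply Theorem \ref{main} to the action of $\Gamma'$, obtaining a tree $T$ and a surjective equivariant map $T\to T_1$. Let $w$ be a vertex of $T$ and let $\Phi$ be the stabilizer in $\Gamma_1$ of its image. The group $\Phi$ acts freely and cocompactly on $T_2$, so it is free of finite rank.

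The subgroup $\rho(\Gamma'_w)$ of $\Phi$ is finitely generated and commensurable with its conjugates. It is infinite by Remark \ref{vfree}. By a theorem of Greenberg (see \cite{ks}), a non-trivial finitely generated subgroup of a free group has finite index in its commensurator. Hence $\rho(\Gamma'_w)$ has finite index in $\Phi$. By Theorem \ref{main}(ii), it acts on $T_1$ through a virtually pro-$p$ group. This proves the claim for $T_1$, and the case of $T_2$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{char}]
Choose a real quadratic field in which $q$ splits, and a totally definite quaternion algebra over it which is split at both places above $q$. The $q$-arithmetic subgroups of its adjoint group are cocompact lattices in $\PGL_2(\Q_q)^2$, with injective projections to both factors. Let $\Gamma_0$ be one of them, small enough to be torsion-free and to have Euler characteristic at least $2$. Then $H^2(\Gamma_0,\Q)\neq0$.

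If $\Gamma_0$ is small enough, the quotient by $\Gamma_0$ of the product of two Drinfeld half planes is a smooth projective surface $S$ (see \cite[Chapter 6]{rz}). Its Berkovich space retracts onto the quotient of the product of the two Bruhat--Tits trees by \cite{berk-contr}, so that its fundamental group is $\Gamma_0$.

The stabilizer in $\Gamma_0$ of a vertex of the first tree is infinite, and it embeds in $\PGL_2(\Z_q)$. Its closure is then infinite and virtually pro-$q$. If $\pi_1(|X_C|)\cong\Gamma_0$, this closure is also virtually pro-$p$ by Theorem \ref{lattice}. Hence $p=q$.
\end{proof}

\begin{rmk}
Theorem \ref{lattice} applies to the simple lattices of \cite{bm}, which are torsion-free and have Euler characteristic at least $2$. Their local actions are large alternating groups, and the compact open subgroups in the closures of their projections have infinitely many non-abelian composition factors. So these lattices are never of the form $\pi_1(|X_C|)$. For $p=0$, the theorem says that all the lattices under consideration which do occur are reducible.
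\end{rmk}

\begin{rmk}
Our results stop short of a full non-archimedean rigidity theorem. One may hope that $T$ is the skeleton of an analytic curve with an action of $\Gamma$, which receives an equivariant morphism from the universal cover of $X_C$. We do not prove this, as our arguments only involve the special fiber. For the same reason, they do not distinguish mixed characteristic from equal characteristic $p$. We also do not know whether Theorem \ref{main} has an analogue for irreducible buildings of higher rank.
\end{rmk}

\end{document}
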